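# Short pants, up to a logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every closed hyperbolic surface of genus $g$ has a pants decomposition of total length at most $g^{7/6}$ times a fixed power of $\log g$. This improves Parlier's bound of order $(g\log g)^{3/2}$ and matches the lower bound of Guth, Parlier and Young up to the logarithmic factor.

## 1. Introduction

By a theorem of Bers [Be], a closed hyperbolic surface can be cut into pairs of pants along curves whose lengths are controlled by the genus $g$. One can try to control the longest curve or the sum of the lengths. This paper is about the sum.

The linear bound of Buser and Seppälä [BSe] for the longest curve gives $O(g^2)$ for the sum, and Parlier [P] recently lowered this to $O((g\log g)^{3/2})$. In the other direction, Guth, Parlier and Young [GPY] showed that random surfaces require $g^{7/6-o(1)}$. Their proof gives a little more. Up to factors $e^{O(g)}$, the surfaces with a decomposition of total length at most $L$ have Weil–Petersson volume at most $L^{6g}g^{-5g}$, while moduli space has volume $g^{2g}$. So most surfaces require a constant times $g^{7/6}$. By contrast, spheres with $n$ cusps need only $O(n\log n)$ [BPS].

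We show that this lower bound is sharp up to a power of $\log g$.

**Theorem 1.1.** *There are universal constants $A,C$ for which every closed orientable hyperbolic surface of genus $g\ge2$ has a pants decomposition of total length at most*
$$A\,g^{7/6}(\log g)^{C}.$$

As in [P], the work lies in finding a short *cut system*: $g$ disjoint simple closed curves with connected complement. This part is combinatorial.

**Theorem 1.2.** *There are universal constants $A',C'$ with the following property. Let $\Gamma$ be a metric graph of total length $L$, embedded in a closed orientable surface of genus $g\geq 2$ with planar complementary regions. Then some cut system runs along $\Gamma$ and has total length at most $A'L\,g^{1/6}(\log g)^{C'}$.*

Here is the idea. The double of a surface has an evident short cut system, so we look for one half of the surface that mirrors the other. On a trivalent graph with $3n$ edges, allowing curves to be $y$ times longer multiplies the number of multicurves by $y^{3n}$. We show that drawing an arc with prescribed ends uses up only a factor of about $n$. Prescribing $n/2$ arcs therefore calls for $y=n^{1/6}$. We first do this while allowing a small amount of extra topology, and then find room for that topology inside an expander.

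The graph model and the removal of topology in batches follow [P], and the passage to pants is from [BPS]. Our count of multicurves is a lattice version of the Thurston volume studied in [M, BCDGW]. We estimate it with the $SU(2)$ character identities familiar from two-dimensional gauge theory [Wi]. Surfaces over a wedge of circles are used as in [Cu], and routing by random walks and the local lemma goes back to [BFU].

Our exponent $C$ is large. We do not determine whether the logarithm can be removed.

## 2. Preliminaries

### 2.1. Definitions and notation

Surfaces are compact and oriented, and may be disconnected. The *size* $|S|$ of a surface is the sum of $\max(0,-\chi)$ over its components. A multicurve is *planarizing* if all components of its complement have genus $0$. On a closed connected surface, such a multicurve contains a cut system.

A *graph* $G$ is a finite ribbon graph with edge lengths $\ell(e)\ge0$, identified with its thickening. Its *faces* are its boundary components. We write $L(G)$ for its total length, $\bar G$ for its mirror image, $G^*$ for its dual, and $+$ for disjoint union. To *simplify* a graph is to prune its leaves and suppress its bivalent vertices.

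Each edge is crossed by a *dual arc*. The length of a curve is the sum of $\ell(e)$ over its crossings with dual arcs. A subsurface $S$ is again a graph: take the spine dual to the pieces of dual arcs in $S$, completed by arcs of weight $0$. Thus $\partial S$ has length $2L(S)$.

A graph has *scale* $y$ if all its edges have length at most $y$. A *diagram* is a graph with one vertex, and a *block* is a diagram with one face. A *random diagram* with $j$ edges, or *chords*, is given by a uniform perfect matching of $2j$ ordered points. Its expected number of faces is $O(\log j)$ [CP].

**Parameters.** Until the end of Section 4.1, $a\ge10$ is a fixed integer and $n$ is large. Set
$$Q=\lceil\log n\rceil,\qquad \varepsilon=Q^{-a},\qquad J=\Big\lceil\frac{\log n}{6\log Q}\Big\rceil,\qquad \kappa=\frac1{2J}.$$
Then $Q^J\le Qn^{1/6}$ and $\kappa\le 3\log Q/\log n$. The letter $W$ stands for any quantity bounded by $Q^{O(1)}$. Implied constants may depend on $a$.

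**Labels.** A *labelling* of $G$ is a map to a wedge of circles which sends vertices to the base point and each edge $e$ to a word of length at most $\ell(e)$. Subsurfaces inherit labellings. Let $[G]$ be the formal sum of the conjugacy classes of the faces, with the conventions $[1]=0$ and $[w^{-1}]=-[w]$.

We write $G\sim G'$ *at cost* $k$ if $\big||G|-|G'|\big|\le k$ and $[G]-[G']=[H]$ for some labelled $H$ with $|H|\le k$. Nothing is required of the lengths in $H$. Costs add under composition and disjoint union. We use three kinds of moves.

**(M1)** Changing the spine or increasing lengths is free. Adding or throwing away a graph $H$ costs $|H|$. Adding, deleting or relabelling an edge, or merging two vertices, costs $O(1)$, since the complement of $G-e$ in $G$ consists of a pair of pants and annuli.

**(M2)** Cutting $G$ into a subsurface $S$ and its complement costs at most the number of faces of $S$. Indeed $[\,\cdot\,]$ and $\chi$ are additive, so only discs affect the total size.

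**(M3)** Two boundary intervals, each divided into $k$ parts, can be joined by a *strip*. This is a rectangle divided into $k$ *lanes*, with a hole after every $t$-th lane. It amounts to adding one edge of length $0$ for each group of $t$ lanes, and costs $O(1+k/t)$. An arc crossing a lane can be pushed onto this edge and the two sides of its group. So arcs in distinct lanes have total length at most $t$ times that of the two intervals.

We ignore roundings of sizes, which (M1) absorbs.

### 2.2. Useful lemmas

For a diagram $D$, let $\hat D\subset D$ be the graph formed by its faces, pushed slightly inside, and its dual arcs. The complement consists of a disc and annuli.

**Lemma 2.1.** *Let $n/W\le j\le n$. Each of the following replacements costs $O(f+\varepsilon j)$ and produces graphs of scale $Wy$.*

*(a) A graph of size $j$ with $f$ faces and length at most $yj$, by a block of size $j$.*

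*(b) A graph of length at most $yj$, made of at most $j$ chords attached on the same side of $f$ intervals or circles, by the diagram obtained by concatenating these.*

*(c) A block of size $j$ and scale $y$, by blocks of prescribed sizes at least $n/W$ adding up to $j$. Here $f=1$.*

*(d) A diagram $D$ of size $j$ and scale $y$ with $f$ faces, by a labelled copy of $D^*$.*

*Proof.* (a) Add edges to merge the faces, and make the graph trivalent. Give the $\varepsilon j$ longest edges trivial labels and length $0$. Partition the vertices into subtrees with between $1/\varepsilon$ and $3/\varepsilon$ vertices, and contract these. Merge the resulting vertices, and then merge the faces again.

Finally adjust the size by adding trivial handles or deleting pairs of edges. Deleting one edge of a block creates two faces, and deleting an edge between them gives a block again.

(b) Trivialize the longest edges as before. Delete edges to break the intervals and circles into pieces with at most $1/\varepsilon$ edges. Contract the pieces and merge them in order.

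(c) Deleting pairs of edges gives nested blocks. Apply (a) to the regions between them.

(d) Apply the proof of (b) to $\hat D$, merging only pieces of the same circle. ∎

The next lemma lets many blocks share one random permutation.

**Lemma 2.2.** *Let $G_1,\dots,G_{1/\varepsilon}$ be blocks with $j$ edges and scale $y$, where $n/W\le j\le n$. Then $\sum G_i\sim\sum D_i$ at expected cost $O(j)$, where each $D_i$ is a random diagram with $j$ edges and scale $Wy$. The $D_i$ need not be independent.*

*Proof.* The graph $\hat G_i$ is a circle with $j$ chords. It has an outer and an inner face, and each of the $2j$ edges of the circle lies between the two. Join the inner face of $\hat G_i$ to the outer face of $\hat G_{i+1}$ by a strip with $2j$ lanes and $t=1/\varepsilon$.

This gives $2j$ disjoint proper arcs of total length $Wyj$. Each crosses every circle once, and every circle edge is crossed once. Homotope the labelling to be constant on these arcs, which adds at most $Wyj$ to each $L(\hat G_i)$. Cut along the arcs, and glue their left sides to their right sides by a uniform permutation. By (M1) and (M3), all this costs $O(j)$.

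The new surface contains disjoint graphs $H_i$, made of circles and the chords of $\hat G_i$. The map sending a chord end to the next one on its circle is a uniform permutation. Start each cycle at its least element, and concatenate the cycles in decreasing order of these elements. This gives a uniform linear order, hence a random diagram.

Each $H_i$ has $O(\log j)$ circles and faces in expectation. Since $\chi(H_i)=\chi(\hat G_i)$, the complement of the $H_i$ has expected size $O(j)$. Throw it away and apply Lemma 2.1(b). ∎

A *procedure* is a randomized sequence of moves whose decisions depend on graphs and lengths, but never on labels. It may also *shuffle* a block of scale $y$, that is, replace it at no cost by a fresh random diagram of the same size and scale $Wy$. The *kind* of a shuffle consists of its size, its wedge, and its scale rounded up to a power of $Q$.

**Lemma 2.3.** *Consider $\varepsilon^{-3}$ procedures, each shuffling a total size at most $M$, with at most $1/\varepsilon$ kinds of shuffle in all. The shuffles can be realized by equivalences of the union, at expected cost $O(\varepsilon^{-2}M)$, so that each procedure taken alone keeps its law.*

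*Proof.* While at least $\varepsilon^{-2}$ procedures are unfinished, $1/\varepsilon$ of them are waiting for the same kind of shuffle. Serve these by Lemma 2.2. Each answer is uniform conditionally on the whole past. Serve the last $\varepsilon^{-2}$ procedures by throwing away their blocks and supplying trivially labelled random diagrams. ∎

We now translate equivalences back into topology. Call a graph $X$ *standard* if each component has one face and positive genus, and its edges have length $1$ and are labelled by distinct generators. An *expansion* of $X$ is a surface obtained by replacing the union of its vertex discs by any surface $\Delta$ with the same boundary. Its *excess* is $|\Delta|$. Lengths are still measured by the dual arcs of $X$.

To *close up* a labelled surface is to cap its trivial faces and to join mutually inverse faces by annuli, for as long as possible. This does not increase its size.

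**Lemma 2.4.** *If $X$ is standard and $[G]=[X]$, then closing up $G$ gives an expansion of $X$ of excess at most $|G|-|X|$. Lengths of curves and edges of $G$ do not increase.*

*Proof.* After a homotopy in a collar, the boundary of the closed-up surface $Y$ is labelled exactly as $\partial X$. Make the map transverse to the midpoints of the circles. For each edge $e$ of $X$, the preimage of the corresponding midpoint contains exactly one arc, and this arc joins the two sides of $e$.

Cutting along these arcs leaves a surface $\Delta$ with one boundary circle for each of the $v$ vertices of $X$. Setting closed components aside, we have $|\Delta|\le v-\chi(\Delta)=\chi(X)-\chi(Y)$. Hence $|\Delta|\le |Y|-|X|$. ∎

**Lemma 2.5.** *Let $X$ be a standard union of blocks, and let $X\sim\sum D_i$ at cost $k$. Here the $D_i$ are diagrams with $s$ edges and scales $w_i$, having $f$ faces in all. Suppose the $D_i^*$ are labelled over a second wedge, with scales $y_i$. Then $X^*$ has a labelling over the second wedge, of length at most $s\sum w_iy_i$, such that $X^*\sim\sum D_i^*$ at cost $O(k+f)$.*

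*Proof.* By Lemma 2.4, the $D_i$ lie disjointly in an expansion of $X$ of excess at most $2k$. Remove a small disc around each of their vertices. Map a thin band around each edge $e$ of $D_i$ so that crossing it reads the label of $e^*$, and map everything else to the base point.

Reading along the dual arcs of $X$ labels $X^*$ with the stated length. The boundary of $\Delta$ minus the discs reads $\sum[D_i^*]-[X^*]$, and this surface has size $O(k+f)$. Finally, $|X^*|=|X|$ and $\sum|D_i^*|=\sum|D_i|+O(f)$. ∎

The last tool counts multicurves. Let $F$ have positive lengths and degrees at most $3$. Multicurves without contractible components correspond to *admissible* vectors $x\in\mathbb N^{E(F)}$. Admissible means that the three entries at each vertex, with missing ones equal to $0$, have even sum and satisfy the triangle inequalities. Put
$$Z(F)=\sum_x e^{-\ell(x)},\qquad \ell(x)=\sum_e\ell(e)x_e .$$
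Simplifying $F$ does not change $Z(F)$.

A *path* is a directed edge path without backtracking. Choose $x$ with probability $e^{-\ell(x)}/Z(F)$, and let $\nu(P)$ be the expected number of strands following $P$. Then $\nu(P)$ is the sum of $\nu$ over the one-edge extensions of $P$ at either given end.

If $P$ has at least two edges and repeats none, let $F_P$ be the result of cutting $F$ along the following arc. It enters from the left at the middle of the first edge, follows $P$, and leaves to the left at the middle of the last edge.

**Lemma 2.6.**

*(a) The terms of $Z(F)$ with $x_e=k$ add up to at most $(k+1)^2e^{-k\ell(e)}Z(F-e)$.*

*(b) If $P$ repeats no edge and has length $r$, then $\nu(P)=O\big(r^{-1}\log(2+r^{-1})\big)$.*

*(c) If all lengths are at least $1/W$, then $Z(F-e)\ge Z(F)/W$ and $Z(F_P)\ge\nu(P)Z(F)/W$.*

*(d) If $F$ is trivalent, dividing all lengths by $Q$ multiplies $Z(F)$ by at least $Q^{3|F|}e^{-4L(F)}$.*

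*Proof.* (a) Let $\chi_k(\theta)=\sin((k+1)\theta)/\sin\theta$. By the Clebsch–Gordan rule, the integral of $\chi_i\chi_j\chi_k$ against $\frac2\pi\sin^2\theta\,d\theta$ on $[0,\pi]$ is $1$ if $(i,j,k)$ is admissible and $0$ otherwise. So $Z(F)$ is an integral, with one angle per vertex, of the product over edges of
$$\sum_{k\ge0}q^k\chi_k(\theta)\chi_k(\phi)=\frac{1-q^2}{(1-2q\cos(\theta+\phi)+q^2)(1-2q\cos(\theta-\phi)+q^2)},$$
where $q=e^{-\ell(e)}$. These factors are positive. Fixing $x_e=k$ replaces one of them by a term of absolute value at most $(k+1)^2q^k$.

(b) For a single edge this follows from (a). Otherwise, join the midpoints of the end edges by a new edge, as long as the part of $P$ between them. If at least $k$ strands follow $P$, divert $k$ of them to the new edge. This is injective and preserves length. By (a), the event has probability at most $\min\{1,(k+1)^2e^{-kr/2}\}$. Sum over $k\geq1$.

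(c) The first claim follows from (a). For the second, slit $F$ along $P$ between the two midpoints. A multicurve with a marked strand following $P$ gives a multicurve of the same length on the slit graph, by placing the slit just left of that strand. This map is injective, so the slit graph has $Z\ge\nu(P)Z(F)$. Deleting one edge at each tip of the slit gives $F_P$, up to leaves.

(d) The parity conditions define a lattice $\mathcal L\supset2\mathbb Z^E$. Let $b$ range over representatives of $\mathcal L/Q\mathcal L$ with entries in $[2Q,4Q)$. These are admissible, and the vectors $Qx+b$ are all distinct. Their new lengths are at most $\ell(x)+4L(F)$. ∎

## 3. Drawing prescribed diagrams

Set $N=\varepsilon^7n$ and $s=\varepsilon^{30}N$. The procedures of this section output diagrams with $s$ chords, called *patterns*. Each pattern is made in one *batch*, and is a random diagram independent of everything drawn before that batch.

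The patterns can therefore be prescribed by a list of independent random diagrams, drawn in advance and not otherwise consulted. To do so, perform each batch conditionally on its pattern being the next on the list. This changes no probabilities.

**Proposition 3.1.** *There are a constant $c>0$ and a procedure which takes a block of size $N$ and scale $y$ and runs for up to $c/\kappa$ rounds. In round $j$ it outputs one block and patterns of total size $d_j$, all of scale $WQ^jy$, and retains a graph of size $N_j\ge N/2$. When stopped, it outputs that graph as a block of the same scale. Total size is conserved, and for every interval $I$ of rounds,*
$$\sum_{j\in I}d_j\ \ge\ \kappa\sum_{j\in I}N_j-O(\kappa N).\tag{1}$$
*The procedure breaks down with probability $O(N^{-1/2})$, shuffles a total size $O(N)$, and has expected cost $O(\sqrt\varepsilon N)$.*

### 3.1. The procedure

Put $\eta=\varepsilon^{10}$, $t=\varepsilon^{-31}$ and $\gamma=\frac1{30}\log N$. Shuffle the block and blow up its vertex into a path. This gives a trivalent graph $F$, the *reservoir*. Give all edges length $y$, and choose the unit of length so that $y=\eta/Q$.

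An edge is *short* if its length is less than $\eta$, and *narrow* if $\nu(e)\le\varepsilon/\eta$. To *lengthen* it is to add $\eta$. The quantities $Z$ and $\nu$ always refer to the current reservoir and unit. Lengths will never be less than $\eta/Q$, so
$$0\le\log Z(F)\le3N\log(2Q/\eta),\qquad \ell(e)\nu(e)\le Q.\tag{2}$$

To *tidy* $F$, delete edges separating distinct faces for as long as possible, discard components of size less than $t$, and simplify. The result is trivalent with at most $N/t=\varepsilon s$ faces. We tidy once at the start. Whenever $F$ is replaced by a tidied subsurface, the complement is set aside as *waste*.

A path turns left or right at each inner vertex. A *run* is a maximal subpath with at least two edges whose turns all agree, so consecutive runs share an edge. The *gain* of a path is
$$\sum_{\text{runs}}\log\frac{r}{\sqrt{\ell\ell'}},$$
where $r$ is the length of the run and $\ell,\ell'$ are the lengths of its end edges. Each term is at least $\log2$.

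A path, possibly trivial, is *cheap* if its length is at most $\varepsilon$ and all its proper initial subpaths have gain less than $\gamma$. A *conflict* is a pair of distinct cheap paths with the same initial vertex and the same final vertex.

**Lemma 3.2.** *At most $N^{1/10}$ cheap paths start at any vertex.*

*Proof.* Fix a first edge and a turning direction. Let $\ell_0,\ell_1,\dots$ be the successive edge lengths and $r_i$ their partial sums. Then
$$\sum_{i\ge1}\frac{\ell_0\ell_i}{r_i^2}\le\ell_0\sum_{i\ge1}\Big(\frac1{r_{i-1}}-\frac1{r_i}\Big)\le1.$$
Hence $\sum e^{-2\,\mathrm{gain}}\le2$ over the paths with a given first edge and number of runs. So there are $O(\gamma e^{2\gamma})$ cheap paths. ∎

**A round.** Choose a constant $K_1$ with $K_1\kappa\log N\ge3\log(2Q/\eta)$. We will then choose $K_2$ large, and finally $c$ small. A round has three stages.

1. Delete $K_2\kappa N$ edges without creating new components, and tidy. By Lemma 2.1, make a block of size $K_2\kappa N$ from the part removed, and shuffle it. Remove a disc at its vertex, so that its chords become proper arcs. This surface is the *stock*, and the chord ends are *slots*. The matching of the slots is revealed only as needed.
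2. Repeat the following while there are more than $\varepsilon N$ short edges and the patterns of this round have total size less than $K_1\kappa N$. If there are $s$ vertex-disjoint conflicts, delete one edge from each and tidy. Otherwise perform a batch.
3. Lengthen all short edges, multiply the unit of length by $Q$, and add the stock to the waste.

To choose the edge deleted from a conflict, explore its two paths edge by edge, and take the first edge that closes a cycle. Both of its ends are reached from the initial vertex by cheap paths avoiding it.

**A batch.** Fix a maximal family of vertex-disjoint conflicts. An edge is *forbidden* if it meets one of these or a path already cut in this batch, or arises from such edges by cutting. Cheap paths which start at a given vertex and avoid forbidden edges are simple and have distinct endpoints.

Choose $\varepsilon N$ short edges and direct them. Mark a small *entry gate* near the middle of the left side of each. Near the middle of every side of every edge, outside the entry gates, mark an exit point. Group the exit points into at most $3\varepsilon N$ disjoint boundary intervals, the *exit gates*. Each contains at most $6/\varepsilon$ exit points and no entry gate. A path *ends in* the gate containing the left exit point of its last edge.

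List the unrevealed slots along the boundary of the stock. Share the first half equally among the gates, in order, and join the stock to $F$ by strips (M3) with one lane per gate. Divide the second half into $m=s/\varepsilon$ equal consecutive *cells*.

A gate is *used* once one of its slots has been revealed in this batch. To *jump* from a gate or cell, reveal the partners of its unrevealed slots in order, until one lies in the desired place. The jump fails after $Q^2$ tries or if no slots remain.

We now play $s$ *tokens*, one after another. A token starts in a uniform cell with $p=1$ and repeats the following *step*.

1. If more than $\varepsilon^2N$ short edges are narrow, lengthen them. The batch is then *interrupted*: this token and the remaining ones fail.
2. Jump to an unused entry gate, with edge $e$. Fail if $e$ is narrow or forbidden.
3. Grow a random path from $e$, which begins with $P$ with probability $\nu(P)/\nu(e)$. Stop as soon as its gain is at least $\gamma$ or $p\,\nu(P)/\nu(e)\le1/N$. The path is *valid* if it stops with length at most $\varepsilon$, avoids forbidden edges, ends in an unused gate, and satisfies $p\,\nu(P)/\nu(e)\ge\varepsilon^{11}/N$. Fail if it is not valid.
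4. Let $q$ be the total probability of the valid paths ending in the same gate. Replace $F$ by the simplified $F_P$, where $P$ is the most likely of these paths, with ties broken by a fixed rule. Replace $p$ by $pq$ and move to that gate. If now $p\le6/(\varepsilon N)$, jump to a cell and finish.

A token also fails if a jump fails or if it has not finished after $1/\varepsilon$ steps. At most $6/\varepsilon$ valid paths end in a gate, so the path cut satisfies
$$\varepsilon q/6\le\nu(P)/\nu(e)\le q.\tag{3}$$
In particular, every cut of a token except its last has gain at least $\gamma$, and $p\ge\varepsilon^{11}/N$ throughout.

For each token, condition on the past, its initial cell and the *entire* stock, and couple its final cell maximally with a uniform cell. Take uniform points in the initial cell and in this uniform cell, viewing cells as equal subintervals of $[0,1]$. The $2s$ points are independent and uniform. They define the pattern, and are not consulted by later tokens.

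The successful tokens trace disjoint arcs through the stock, the lanes and $F$. Call a chord of the pattern *realized* if its coupling succeeded and neither of its points shares a cell with another point. Let $S$ be the union of the boundary intervals carrying the cells and the arcs of the realized chords.

The joined surface contains three disjoint subsurfaces: $S$, the cut and tidied reservoir, and the stock cut along its revealed chords. Separate them by (M2), and add the rest to the waste. Turn $S$ into the pattern by Lemma 2.1(b), adding the missing chords by (M1). This ends the batch.

### 3.2. Controlling the batches

**Lemma 3.3.** *A round has $O(\kappa N)$ cuts and $O(\varepsilon^{-2})$ interruptions. Moreover $L(F)=O(\varepsilon N)$ throughout. The constants do not depend on $K_2$ or on $c\le1$.*

*Proof.* Consider $\Phi=\sum_e\log\big(\min(\ell(e),1)\,Q/\eta\big)$, whose terms lie between $0$ and $O(\log Q)$. Apart from $O(1)$ edges near its ends, a cut removes the edges shared by consecutive runs and creates one edge for each run, of the same length as the run. All other edges keep their lengths. So a cut changes $\Phi$ by at least its gain minus $O(\log Q)$.

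The number of edges never increases, so the other operations of the round lower $\Phi$ by $O(N\log Q)$ in all. Hence there are $O(N\log Q/\gamma)=O(\kappa N)$ cuts of gain at least $\gamma$. There is at most one other cut per token.

A cut also increases the number of short edges by at most $O(1)$, while an interruption decreases it by at least $\varepsilon^2N$. Finally, a cut adds at most $\varepsilon$ to $L(F)$, and the lengthenings of a round add $O(\eta N)$. ∎

Each try of a jump succeeds with probability at least $1/10$. So for $K_2$ large, half of the stock remains unrevealed, except with exponentially small probability. Otherwise we declare a breakdown. We also do so if the initial diagram has more than $cN$ faces, which has probability $O(N^{-1}\log N)$, or if $|F|<N/2$.

**Lemma 3.4.** *For $c$ small, the last type of breakdown has probability at most $e^{-N}$.*

*Proof.* Let $k_1$ count the edges deleted from conflicts, $k_2$ those deleted while tidying, and $k_3$ the total size of discarded components. There are $O(cN)$ cuts and deletions for the stock, and only cuts create components. Thus $k_2\le k_1+O(cN)$, and the current size $N'$ satisfies
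$$N'+k_1+k_2+k_3=N+O(cN).$$
If $N'<N/2$ and $c$ is small, then $k_1+k_3\ge N/10$. We count the initial diagrams for which this can happen by undoing the procedure.

All lengths are integer multiples of the initial edge length. In these terms $L(F)\le YN$, where $Y=WQ^{c/\kappa}=N^{O(c)}$. We need the following data.

- The final graph has at most $e^{O(N)}N^{N'}$ possible types and $N^{O(cN)}$ choices of lengths.
- A cut is undone by restoring $O(1)$ leaves and gluing two boundary intervals. This has $N^{O(1)}$ possibilities, as does undoing a deletion for the stock.
- The lengthenings of a round concern $O(N)$ edges in at most $W$ sets. All rounds together give $W^{cN/\kappa}=N^{O(cN)}$ possibilities.
- The other deletions come in at most $W$ groups. To undo a group, first recover the graph in which its edges are severed but not removed. This means restoring components of size less than $t$, and trees attached at an *unordered* set of points. Over all groups there are $O(N)$ such points among $WYN$ positions, and $O(N)$ edges of total length at most $WYN$. This gives $(WY)^{O(N)}=N^{O(cN)}$ possibilities.

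It remains to match the severed ends. For tidying there are at most $(CN)^{k_2}$ choices in all, with $C$ a constant. For a group of $s$ conflicts, it suffices to give the set of initial vertices and, for each, two cheap paths and two half-edges. By Lemma 3.2, there are at most $\binom{2N}s(9N^{1/5})^s\le N^{s/2}$ choices.

The initial graph determines the diagram up to $e^{O(N)}$ choices. For small $c$, the number of diagrams is therefore at most
$$N^{N'+k_2+k_1/2+O(cN)}\le N^{0.96N}.$$
There are at least $(N/2)^N$ diagrams in all. ∎

**Lemma 3.5.** *The expected number of unrealized chords in a round is $O(\sqrt\varepsilon\,\kappa N)$.*

*Proof.* We first condition only on what has been revealed, so the rest of the stock is uniformly matched. We claim that an uninterrupted step fails with probability $O(\varepsilon)$.

At most $\varepsilon^{28}N$ slots are revealed in a batch. Hence a jump fails with probability $O(\varepsilon)$, and each entry edge is chosen with probability at most $2/(\varepsilon N)$. The entry edge is narrow or forbidden with probability $O(\varepsilon)$.

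By (2), the probability that the step grows a path containing a given directed edge $f$ among its first $2\varepsilon^{-10}$ edges is at most
$$2\varepsilon^{-10}\cdot\frac2{\varepsilon N}\cdot\frac\eta\varepsilon\cdot\nu(f)\le\frac{\varepsilon^{-13}}N.\tag{4}$$
Paths of length at most $\varepsilon$ have at most $\varepsilon^{-10}$ edges. Only $O(\varepsilon^{19}N)$ edges are forbidden or have a side in a used gate, so these cause failure with probability $O(\varepsilon)$.

At most $pN$ unstopped paths have any given number of edges. So a path of length at most $\varepsilon$ violates the last validity condition with probability at most $2\varepsilon^{-10}\varepsilon^{11}$.

Suppose next that the path avoids forbidden edges until its length exceeds $\varepsilon$. At that moment it has at most $Q$ runs. Put $r=\eta\varepsilon^{-3}$. By Lemma 2.6(b), the first run is longer than $r$ with probability $O(Q\eta/(\varepsilon r))=O(\varepsilon)$. The lemma applies because a simple path extended by one edge repeats no edge.

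Otherwise the later runs have total length at least $\varepsilon/2$. On a multicurve $x$, sum the lengths of the next $Q$ runs over all directed changes of turn. The result is at most $4Q\ell(x)$, and $\mathbb E\,\ell(x)\le3QN$ by (2). So in expectation $O(Q^2N/\varepsilon)$ changes of turn are followed by $Q$ runs of total length at least $\varepsilon/2$. Each lies within distance $r$ after at most $rQ/\eta$ starting positions. This case therefore has probability
$$O\Big(\frac1{\varepsilon N}\cdot\frac\eta\varepsilon\cdot\frac{rQ}\eta\cdot\frac{Q^2N}\varepsilon\Big)=O(\varepsilon).$$
This proves the claim. By Lemma 3.3, the expected number of failed tokens in a round is $O(\varepsilon\kappa N)$, including those interrupted or out of steps.

Now fix a token and its initial cell. Let $\pi(z)$ be its probability of finishing in cell $z$, given the entire stock. Then $\mathbb E\sum_z\pi(z)^2$ is the probability that two independent plays, with the same stock, finish in the same cell.

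The two plays are identical until they choose different exit gates. The probability that they finish without doing so is at most $6/(\varepsilon N)$, since the final value of $p$ is the probability of the chosen sequence of gates.

After they separate, let them take steps alternately. Say that they *interfere* if one chooses, or reveals a slot in, a gate which the other has so touched since they separated. Until they interfere, every partner is uniform among the slots revealed by neither, so (4) applies. Each play touches $O(Q^2/\varepsilon)$ gates, and a step touches a given gate with probability $O(\varepsilon^{-14}/N)$. So interference has probability at most $\varepsilon^{-17}/N$.

Without interference, the later of the two final jumps is fresh, and hits the other play's cell with probability at most $(1+\varepsilon)/m$. Since $m=\varepsilon^{29}N$, we get $\mathbb E\sum\pi(z)^2\le(1+2\varepsilon)/m$.

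Let $\varphi$ be the token's failure probability, so that $\mathbb E\sum\pi(z)=1-\varphi$. By Cauchy–Schwarz,
$$\mathbb E\sum_z|\pi(z)-1/m|\le\sqrt{2\varepsilon+2\varphi}.$$
This bounds the probability that the coupling fails. Sum over the tokens and apply Cauchy–Schwarz again. Shared cells account for a further $O(\varepsilon s)$ chords per batch in expectation. ∎

*Proof of Proposition 3.1.* We begin with the cost. The $2K_2\kappa N$ gaps between the original slots are distributed among the faces of the cut stock. At most $\varepsilon s$ faces contain more than $t$ gaps. Each revealed chord creates a face with at most $t$ gaps with probability $O(t/\kappa N)$, so a round creates $O(t)$ of these in expectation. The other faces are those of the random diagram.

The reservoir has at most $\varepsilon s$ faces after tidying. The graph $S$ differs from a random diagram only by its missing chords and its number of intervals. So, in expectation, each pass through stage 2 costs $O(\varepsilon s)$, plus $O(1)$ per unrealized chord. The same bound holds for the number of faces it adds to the waste.

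Both $S$ and the waste of a round have length at most $WN$ units. Adjust the waste to size $N_{j-1}-N_j-d_j\ge\kappa N$, and turn it into a block. By Lemma 3.5, the total expected cost is $O(\sqrt\varepsilon N)$. The scales are as claimed because the unit in round $j$ is $Q^jy/\eta$.

For (1), we follow $\log Z(F)$, using Lemma 2.6.

- By (3), a cut multiplies $Z$ by at least $q/W$. So a token lowers $\log Z$ by at most $\log N$, plus $O(\log Q)$ per cut.
- Each deleted or discarded edge lowers $\log Z$ by $O(\log Q)$.
- By Jensen's inequality, lengthening narrow edges lowers it by at most $\varepsilon$ per edge.
- Lengthening any other edge lowers it by no more than deleting that edge would.

These bounds handle a round which ends with at most $\varepsilon N$ short edges. In any other round, $d_j\log N$ is at least the whole range of $\log Z$ in (2), so it bounds the decrease directly.

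The change of unit raises $\log Z$ by at least $3N_j\log Q-O(\varepsilon N)$. Summing over $I$ and using (2) gives
$$\log N\sum_Id_j\ge3\log Q\sum_IN_j-O(N\log Q),$$
which implies (1). ∎

### 3.3. Recycling the waste

**Proposition 3.6.** *Let $n\ge x_0\ge\dots\ge x_J=0$, and suppose each $b_j=(1-\kappa)x_j-x_{j+1}$ is $0$ or at least $\varepsilon^5n$. There is a procedure which takes a block of size $x_0$ and scale $y$. For each $0\le j<J$ it outputs patterns of total size $\kappa x_j$ and a block of size $b_j$, all of scale $WQ^jy$. It breaks down with probability at most $WN^{-1/2}$, shuffles a total size $O(x_0)$, and has expected cost $O(\sqrt\varepsilon\,x_0)$.*

*Proof.* Split the block into parts of sizes $b_k/(1-\kappa)^{k+1}$. The parts with $k\ge j$ have total size $x_j/(1-\kappa)^j$. So it suffices to treat part $k$, of size $M$. From it we need patterns of size $\kappa(1-\kappa)^jM$ and scale $WQ^jy$ for each $j\le k$, leaving a block of scale $WQ^ky$.

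Split the part into blocks of size $N$, and run Proposition 3.1 on all of them, stopping each reservoir after $c/\kappa$ rounds. After round $i$, merge the blocks output and split them into blocks of size $N$, throwing away a remainder smaller than $N$. These have scale $Q^{i+h}y$ for a constant $h$. Use them to start new reservoirs in round $i+h$. The initial blocks likewise start in round $h$.

Consider the first $2J$ rounds. At most $2M/N$ reservoirs are active at once, and each lives for $2cJ$ rounds. So there are $O(M/N)$ reservoirs in all, and only a total size $O(M)$ ever waits, for $h$ rounds at a time.

Let $D(j)$ be the size of the patterns made by the end of round $j$. Summing (1) gives
$$D(j)-D(i)\ge\kappa\sum_{i<l\le j}(M-D(l))-O(\kappa M).$$
The function $D_0(j)=(1-(1-\kappa)^j)M$ satisfies the reverse inequality with error $\kappa M$. Take the last $i\le j$ with $D(i)\ge D_0(i)$. Comparing the two inequalities gives
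$$D(j)\ge D_0(j)-O(\kappa M)\ge D_0(j-O(1)).$$
Thus the required patterns appear at most $O(1)$ rounds late, which changes their scale by a factor $W$. Once they have all appeared, stop and merge everything else into one block. ∎

## 4. Cutting the surface into planar pieces

### 4.1. Finding a double

**Proposition 4.1.** *A standard graph $X$ of size $n$ with $v\le n$ vertices has an expansion of excess $O(v+\sqrt\varepsilon\,n)$ which carries a planarizing multicurve of length $Wn^{7/6}$.*

*Proof.* Write $k=v+\sqrt\varepsilon\,n$ and $M=\varepsilon^4n$. By Lemma 2.1, replace $X$ by blocks of size $M$ and scale $W$. Arrange them in $\varepsilon^{-3}$ rows of $1/\varepsilon$ blocks. For $0\le j<J$, put
$$u_j=\kappa(1-\kappa j)M,\qquad v_j=\kappa^2jM.$$
Each row is one procedure, which treats its blocks in order. Each block receives lists $\mathcal U_j$ of independent random diagrams with $s$ chords, of total size $u_j$. We then do the following.

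1. Apply Proposition 3.6 with $x_j=(1-\kappa j)M$ for $j<J$, taking the patterns from $\mathcal U_j$. The output blocks have sizes $v_j$, except that the last is larger by $M/2$. Split off from it a block $R'$ of size $M/2$. Split and shuffle the rest into lists $\mathcal V_j$ of diagrams with $s$ chords, of total size $v_j$.
2. Make the block $(\bar R')^*$ standard, using new generators of a second wedge. Apply Proposition 3.6 to it with $x_i=\kappa(J-i)M$. For $i=J-1-j$, the patterns have size $v_j+\kappa^2M$ and the block has size $u_j-\kappa^2M$. Take patterns of size $v_j$ from $\mathcal V_j$. Merge the others with the block, then split and shuffle the result to form the next list $\mathcal U_j$.

The first lists of a row are drawn freely, and we throw away their patterns. We also throw away the last lists. This costs $O(M)$ per row.

Only three sizes and $O(J)$ scales are shuffled, so Lemma 2.3 applies. There is therefore an outcome with no breakdown, in which the total cost and the total number of faces of the listed diagrams are $O(k)$.

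Let $R$ be the union of the blocks $R'$. Every remaining listed diagram $D$ occurs once over each wedge, with scales $WQ^j$ and $WQ^{J-j}$ for some $j$. Using Lemma 2.1(d) over the first wedge, we have
$$X\sim R+\sum D^*\quad\text{over the first wedge},\qquad \bar R^{\,*}\sim\sum D\quad\text{over the second}.$$
Lemma 2.5 now labels $\bar R$ over the first wedge so that
$$X\sim R+\bar R\quad\text{at cost }O(k),\qquad L(R)+L(\bar R)\le WnQ^J\le Wn^{7/6}.$$

Write $[X]=[R]+[\bar R]+[H]$ with $|H|=O(k)$. Close up $H$, and discard its closed components, discs and annuli. Up to inversion, its faces are now among those of $X$, $R$ and $\bar R$. After a homotopy, the arcs in the preimages of the midpoints therefore number at most $Wn^{7/6}$. These arcs define a labelled spine of that length with the same faces. Make it trivalent, so that it has $O(k)$ vertices.

Label $\bar H$ trivially. Remove a disc at each vertex of $R+H$ and of $\bar R+\bar H$, and glue corresponding circles. The resulting surface $G$ satisfies $[G]=[X]$ and $|G|\le n+O(k)$.

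Each edge and its mirror image form a closed curve. These curves are disjoint. They cut $G$ into doubles of annuli along intervals of one boundary circle, and such pieces are planar. Together with the faces of $G$, they form the required multicurve in the expansion given by Lemma 2.4. ∎

### 4.2. The inductive step

**Proposition 4.2.** *Let $G$ be a connected graph of large genus $g$ and length $L$. Some multicurve of length $Lg^{1/6}(\log g)^{O(1)}$ cuts $G$ into*

- *planar pieces,*
- *pieces of genus at most $0.9g$ and total length at most $(1+o(1))L$, and*
- *pieces of genus $O(g/\log g)$ and total length $O(L)$.*

*Proof.* Put $\lambda=\lceil\log g\rceil$. Deleting edges between distinct faces splits off only planar pieces. So we may assume that $G$ has one face and is trivalent.

**An expander.** Partition the vertices into trees with between $\lambda^4$ and $3\lambda^4$ vertices. We will delete only edges outside these trees. First delete all such edges at any tree that meets an edge longer than $\lambda^8L/g$. There are $O(g\lambda^{-4})$ of them.

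Then repeat two operations for as long as possible. If a set of $i$ trees, at most half of those in its component, is left by fewer than $i\lambda^2$ edges, delete these edges. If a component has several faces, delete an edge between two of them.

The first operation charges $\lambda^2$ to each tree $O(\lambda)$ times. The second is used no more often than there are other deletions. So $O(g/\lambda)$ edges are deleted, and the complement of the remaining subgraph has genus $O(g/\lambda)$. We are done unless some component $G_1$ has genus greater than $0.9g$.

Colour the non-tree edges of $G_1$ red or blue at random. By Chernoff's bound and a union bound, we may assume that at least $0.8g$ edges are blue, and that any $i$ trees, at most half of the total, are left by at least $i$ red edges.

The trees and the red edges form a graph with edge expansion $\Omega(\lambda^{-8})$. Indeed, a set of $i$ vertices, at most half of the total, either splits $\Omega(i\lambda^{-8})$ trees or is close enough to a union of trees to be left by $\Omega(i\lambda^{-4})$ red edges. Consider the lazy walk on this graph which takes each incident edge with probability $1/6$. By Cheeger's inequality, it is within $o(1)$ of uniform after $T=\lambda^{20}$ steps.

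**Terminals.** Divide the face of $G_1$ into stretches of $\lambda^{50}$ corners, and choose a random corner, a *terminal*, in each. For a terminal $u$, let $\theta(u)$ be the sum, over the other terminals $u'$, of the probability that independent $T$-step walks from $u$ and $u'$ meet.

The walk is doubly stochastic, so $\mathbb E\,\theta(u)=O(T^2\lambda^{-50})=o(1)$. Fix the terminals so that all but a fraction $o(1)$ are *good*, meaning that $\theta(u)\le1/100$.

Any disjoint pairs of good terminals can be joined by vertex-disjoint paths with at most $2T$ edges, none of them blue. To see this, couple the two walks of each pair so that their endpoints agree with probability $0.99$, independently for different pairs. The bad events are that the endpoints of a pair differ, or that walks of two different pairs meet. The events sharing a pair with any given event have total probability at most $0.06<1/4$. By the Lovász local lemma, they can all be avoided.

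Group the stretches into *intervals* of $\lambda$ consecutive stretches. Keep those in which at least half of the terminals are good, and reserve a thousandth of these. The reserved intervals contain $\Omega(g\lambda^{-50})$ disjoint subintervals with three good terminals each. Call them *spare vertices*.

Let $B\subset G_1$ be the ribbon graph whose vertices are the other kept intervals, pushed slightly inside, and whose edges are the dual arcs of blue edges joining them. It has $O(g\lambda^{-51})$ vertices and at least $0.7g$ edges. Delete edges between distinct faces and discard tree components. This gives a graph $X\subset B$ of the same genus, which we regard as standard.

**Embedding the expansion.** Suppose first that $|X|\ge g/\lambda$. Apply Proposition 4.1 with $a=102$. We obtain an expansion $Y$ with $|\Delta|=O(g\lambda^{-51})$, and a planarizing multicurve $\mu$ which crosses dual arcs $g^{7/6}\lambda^{O(1)}$ times.

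We may view $Y$ as $X$ with $\Delta$ attached along one boundary segment at each vertex. Choose this segment in a corner containing a good terminal. The multicurve $\mu$ meets $\Delta$ in closed curves and in $g^{7/6}\lambda^{O(1)}$ arcs ending on these segments. Push the inessential arcs into $X$. By Euler's formula, the other arcs fall into $O(g\lambda^{-51})$ parallel classes.

Let $Y'\subset Y$ be $X$ together with one band for each class. The components of $\mu$ lying in $Y'$ are planarizing for $Y'$, since their complement lies in $Y\setminus\mu$.

At each vertex, gather the band ends by a balanced binary tree. Place the inner vertices of these trees at spare vertices, respecting cyclic orders, and attach each root at the chosen terminal. Realize the tree edges and the bands by disjoint paths between terminals. This embeds $Y'$ in $G_1$.

Between consecutive crossings of dual arcs of $X$, a curve now passes through $O(\lambda)$ intervals and paths, each of length $\lambda^{O(1)}L/g$. So $Y'$ has a planarizing multicurve of length $Lg^{1/6}\lambda^{O(1)}$. If instead $|X|<g/\lambda$, take $Y'$ empty and use no paths.

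**The remaining pieces.** Let $U$ be a neighbourhood of the union of $\partial G_1$, $B$ and the paths. The paths have total length $O(g\lambda^{-50}\cdot T\lambda^8L/g)=o(L)$.

The genus of $U$ exceeds that of $B$ by $O(g\lambda^{-50})$. Genus is superadditive over disjoint subsurfaces, so $U\setminus Y'$ has genus $O(g/\lambda)$. Its length is $O(L)$.

Finally, $G_1\setminus U$ has length at most $L(G_1)+o(L)$. It lies in the connected graph obtained from $G_1$ by deleting at least $0.7g$ blue edges, so its genus is less than $0.9g$. The boundaries of all the pieces have total length $O(L)$. ∎

*Proof of Theorem 1.2.* Let $\Psi(g)$ be the least constant such that every graph whose components have genus at most $g$ has a planarizing multicurve of length at most $\Psi(g)L$. Repeatedly cutting along nonseparating simple cycles shows that $\Psi(g)\le2^g$.

For a connected graph of large genus $g$, Proposition 4.2 bounds the ratio of this length to $L$ by
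$$g^{1/6}(\log g)^{C'}+(1+o(1))\,\Psi(0.9g)+O(1)\,\Psi\big(O(g/\log g)\big),$$
with $C'$ universal. Since $0.9^{1/6}<1$, induction gives $\Psi(g)=O(g^{1/6}(\log g)^{C'})$.

Apply this to a neighbourhood of $\Gamma$ and add its faces. The resulting multicurve is planarizing for the closed surface, so it contains a cut system. ∎

### 4.3. Pants decompositions

The following lemma is essentially in [BPS]; see also [P].

**Lemma 4.3.** *A connected planar graph of length $L$ with $b\ge2$ faces can be cut into spheres with at most three holes by curves of total length $O(L\log b)$.*

*Proof.* Choose dual arcs forming a spanning tree on the faces. A neighbourhood of these arcs and the faces has one further boundary curve $\beta$, of length at most $2L$. Join each face to $\beta$ by an arc of length $0$. This orders the faces.

Bisect the order repeatedly. For each resulting set of faces, take a curve surrounding those faces, their arcs and the part of $\beta$ between them. Nested neighbourhoods make these curves disjoint, and each level of the bisection has length at most $6L$. ∎

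*Proof of Theorem 1.1.* A closed hyperbolic surface of genus $g$ contains an embedded graph with $O(g)$ edges and total length $O(g)$ whose complementary regions are discs and annuli. It is obtained by triangulating the thick part; see [P, Lemma 2.1] or [Bu, Section 4.5].

The bound on $\Psi$ gives a planarizing multicurve for this graph of length $O(g^{7/6}(\log g)^{C'})$, and at most $g$ of its curves are needed. The pieces have $O(g)$ faces in all, and their total length obeys the same bound. Apply Lemma 4.3 to each.

All these curves, together with the faces of the graph, cut the surface into spheres with at most three holes. Discard contractible curves and repetitions, and pass to geodesics. This gives a pants decomposition of total length $O(g^{7/6}(\log g)^{C'+1})$. ∎

## References

[BPS] F. Balacheff, H. Parlier, S. Sabourau, *Short loop decompositions of surfaces and the geometry of Jacobians*, Geom. Funct. Anal. 22 (2012).

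[Be] L. Bers, *An inequality for Riemann surfaces*, in Differential Geometry and Complex Analysis, Springer, 1985.

[BCDGW] G. Borot, S. Charbonnier, V. Delecroix, A. Giacchetto, C. Wheeler, *Around the combinatorial unit ball of measured foliations on bordered surfaces*, arXiv:2110.12538.

[BFU] A. Broder, A. Frieze, E. Upfal, *Static and dynamic path selection on expander graphs: a random walk approach*, Random Structures Algorithms 14 (1999).

[Bu] P. Buser, *Geometry and Spectra of Compact Riemann Surfaces*, Birkhäuser, 1992.

[BSe] P. Buser, M. Seppälä, *Symmetric pants decompositions of Riemann surfaces*, Duke Math. J. 67 (1992).

[CP] S. Chmutov, B. Pittel, *The genus of a random chord diagram is asymptotically normal*, J. Combin. Theory Ser. A 120 (2013).

[Cu] M. Culler, *Using surfaces to solve equations in free groups*, Topology 20 (1981).

[GPY] L. Guth, H. Parlier, R. Young, *Pants decompositions of random surfaces*, Geom. Funct. Anal. 21 (2011).

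[M] M. Mirzakhani, *Growth of the number of simple closed geodesics on hyperbolic surfaces*, Ann. of Math. 168 (2008).

[P] H. Parlier, *The full length of short pants*, arXiv:2611.12473.

[Wi] E. Witten, *On quantum gauge theories in two dimensions*, Comm. Math. Phys. 141 (1991).
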